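# The moduli space of unfoldings of saddle-nodes and parabolic points

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the realization problem for generic unfoldings of planar saddle-nodes, under orbital equivalence and under conjugacy, and for generic unfoldings of parabolic fixed points. The codimension is arbitrary and no analytic center manifold is assumed. Every such unfolding has an explicit convergent normal form, unique up to a linear map. A bounded holomorphic candidate for the unfolded Martinet–Ramis or Écalle–Voronin modulus is realized if and only if it satisfies an explicit wall-crossing identity.

## 1. Introduction

### 1.1 Previous results

Écalle [E1], Voronin [V] and Martinet–Ramis [MR] found complete functional moduli for a single parabolic point or saddle-node, and showed that every candidate modulus is realized. Complete moduli for unfoldings were found in [MRR, Ri, RT1, R1]. They are only piecewise holomorphic in the parameter, and most candidates are not realized. Rousseau and Teyssier [RT1] single out the identification of the moduli space as the most important question left by their work.

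The best previous results are these.

- Christopher and Rousseau [CR] solved it for parabolic points of codimension 1.
- Hurtubise and Rousseau [HR] solved it for linear systems.
- Rousseau and Teyssier [RT2] solved it for saddle-nodes with a persistent analytic center manifold, a nongeneric case. They also extended to that case the unique normal forms of Loray [L] and Schäfke–Teyssier [ST].

The general saddle-node is stated as open in [RT2], and the parabolic point of codimension $k>1$ in [RT2, R2]. We solve both.

### 1.2 Setting

Fix $k\ge1$, the polynomial $P=x^{k+1}+\varepsilon_{k-1}x^{k-1}+\dots+\varepsilon_0$, and $a\in\mathbb C\{\varepsilon\}$. All families are germs at $\varepsilon=0$. We study equations
$$\frac{dy}{dx}=y\Big(\frac{1+ax^k}{P}+g(x,y,\varepsilon)\Big),\tag{1}$$
with $g$ holomorphic for small $(x,\varepsilon)$ and $y$ in an annulus. The equation has *saddle-node type* if $yg$ extends holomorphically to the disc.

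Every generic unfolding of a parabolic point is the holonomy of an equation (1) along $|y|=1$. Every generic unfolding of a saddle-node is conjugate to
$$(Q+Ph)^{-1}\big(P\partial_x+y(1+ax^k+Pg)\partial_y\big),\tag{2}$$
with $g$ of saddle-node type, $h$ holomorphic, and $Q$ a polynomial in $x$ of degree $\le k$, nonzero at the origin (see §2). Up to the rotations $x\mapsto e^{2\pi im/k}x$, equivalences preserve $\varepsilon$, $a$ and each root of $P$, and conjugacies also preserve $Q$. We consider only such equivalences.

### 1.3 Normal forms

Let $A_m=\{e^{-m}\le|y|\le e^m\}$. For $r>0$ put $q=1-(x/r)^{2k}$. Let $b$ be the polynomial of degree $\le k$ with $qb\equiv1+ax^k \pmod P$. A *normal form of radius $r$* is an equation
$$\frac{dy}{dx}=q\,y\Big(\frac bP+R\Big),\qquad R=\sum_{m=0}^{k-1}x^mf_m(y,\varepsilon).\tag{3}$$
Here the $f_m$ are holomorphic near $A_4\times\{0\}$ and have no $y^0$ term, and $r|R|<\delta$ for $|x|\le r$, $y\in A_4$. The constant $\delta>0$ depends only on $k$.

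**Theorem A.**

1. For all small $r$, a generic unfolding of a parabolic point is conjugate to the holonomy of a normal form of radius $r$.
2. For all small $r$, a generic unfolding of a saddle-node is orbitally equivalent to a normal form of radius $r$ with $yR$ holomorphic for $|y|\le e^4$. It is conjugate to
$$\frac1{B+PE}\Big(\frac Pq\,\partial_x+y(b+PR)\,\partial_y\Big).\tag{4}$$
Here $B(x,\varepsilon)$ has degree $\le k$ in $x$. The function $E(x,y,\varepsilon)$ has degree $<k$ in $x$, is holomorphic for $|y|\le e^4$, and vanishes at $y=0$.
3. Let $r$ be small in terms of $k$ and $a(0)$. Two normal forms of radius $r$ are equivalent if and only if they differ by a map $y\mapsto\lambda(\varepsilon)y$. The same holds for the fields (4) under conjugacy.

The coefficients of a normal form are holomorphic on a full neighborhood of $\varepsilon=0$ and satisfy no relations.

### 1.4 The modulus and the wall-crossing identity

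The field $P\partial_x$ has $2k$ separatrices $\sigma_j$ at infinity, in the directions $e^{i\pi j/k}$. They leave $\infty$ for odd $j$ and tend to $\infty$ for even $j$. *Sector $j$* is the region near $\infty$ between $\sigma_j$ and $\sigma_{j+1}$.

Call $\varepsilon$ *stable* if the roots are simple and there is no homoclinic loop. The separatrices then cut the plane into $k$ strips, the *zones*.

Let $t=a\log x+O(1/x)$ be the primitive of $(1+ax^k)/P$ at infinity. Along each zone, (1) has a first integral $\log y-t+w$ with $w$ bounded. We normalize these so that $w$ has a single limit at each root and the $k+1$ limits sum to zero (§5). Let $H_j$ be the first integral of the zone containing sector $j$, with the branch $j\pi/k\le\arg x\le(j+1)\pi/k$ of $t$. The *modulus* is the collection of maps $\psi_j$ defined by
$$H_j=\psi_j(H_{j-1})\quad\text{along }\sigma_j .$$
These are the transition maps of [RT1, R1], in logarithmic coordinates.

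Write $F^{[\mu]}(u)=F(u+\mu)-\mu$. Then $\psi_{j+2k}=\psi_j^{[2\pi ia]}$, and we extend all indexed families of maps by this rule.

A *datum* is a family $\psi_j(u)=u+\varphi_j(u,\varepsilon)$, $0\le j<2k$, such that for some $M$:

- $\varphi_j$ is holomorphic and bounded for $(-1)^j\operatorname{Re}u>M$ and small stable $\varepsilon$;
- $\varphi_j$ is $2\pi i$-periodic and tends to $0$ as $(-1)^j\operatorname{Re}u\to+\infty$.

It has *saddle-node type* if $e^{\psi_j(u)}-e^u$ is independent of $u$ for even $j$.

The *periods* of $P$ are the sums $2\pi i\sum_{x\in I}1/P'(x)$ over nonempty proper sets $I$ of roots. A *wall point* is a parameter with simple roots and a homoclinic loop, at which only one partition $\{I,I^c\}$ has a real period.

Suppose the loop leaves $\infty$ as $\sigma_p$ and returns as $\sigma_l$, with $0\le p,l<2k$. Sectors $p-1$ and $l$ lie on one side of it, with $n_1$ roots. Sectors $p$ and $l-1$ lie on the other side, with $n_2$ roots. The branch of $t$ on $\sigma_p$, continued along the loop, exceeds the branch on $\sigma_l$ by a constant $\Lambda$. The loop meets the convex hull of the roots, so $\operatorname{Re}\Lambda\to+\infty$ as $\varepsilon\to0$.

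The $+$ side of the wall is the one where the perturbed $\sigma_p$ passes through sector $l-1$. Given the one-sided limits $\psi^\pm$ of a datum, define maps $\kappa_j^\pm$ by
$$\begin{aligned}
\kappa^+_{p-1}&=(\kappa^+_l\circ\psi^+_l)^{[\Lambda]},&\kappa^+_{l-1}&=(\kappa^+_p\circ\psi^+_p)^{[-\Lambda]},\\
\kappa^-_{p}&=(\kappa^-_{l-1}\circ(\psi^-_l)^{-1})^{[\Lambda]},&\kappa^-_{l}&=(\kappa^-_{p-1}\circ(\psi^-_p)^{-1})^{[-\Lambda]},
\end{aligned}\tag{5}$$
and $\kappa_j^\pm=\mathrm{id}$ for the other indices mod $2k$.

Each formula in (5) is explicit unless its unknown occurs on both sides, which requires $l\equiv p\pm1$. In that case it is a Koenigs equation, and iteration converges geometrically to its unique solution $u+o(1)$. As $\varepsilon\to0$, the $\kappa_j^\pm$ tend to the identity on every vertical strip.

Put $\chi_j^\pm=\kappa_j^\pm\circ\psi_j^\pm\circ(\kappa_{j-1}^\pm)^{-1}$. The *wall-crossing condition* is:

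> **(W)** At each small wall point the limits $\psi^\pm$ exist, and there are constants $\mu_j$, $j\in\mathbb Z/2k$, with $|\mu_j|\le1$ and
> $$\chi_j^-(u+\mu_{j-1})=\chi_j^+(u)+\mu_j,\qquad n_1\mu_{p-1}+n_2\mu_p=0 .$$

The identity is required on a fixed vertical strip in $(-1)^j\operatorname{Re}u>M+2$. By analytic continuation the choice of strip is irrelevant for small $\varepsilon$.

For vector fields (2), a datum consists of maps $(u,\xi)\mapsto(\psi_j(u),\xi+\zeta_j(u))$. Here $\psi$ has saddle-node type, and the $\zeta_j$ satisfy the same conditions as the $\varphi_j$ and vanish for even $j$. Formulas (5) and (W) keep their meaning, with $\mu_j\in\mathbb C^2$. The operation $[\,\cdot\,]$ and the constraints on the $\mu_j$ concern the first coordinate.

**Theorem B.** Fix $a$, and also $Q$ for the conjugacy problem. The following hold for parabolic unfoldings, for saddle-node unfoldings under orbital equivalence, and for saddle-node unfoldings under conjugacy.

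1. The modulus is a datum of the corresponding type and satisfies (W).
2. Every such datum satisfying (W) is the modulus of an unfolding.
3. Two unfoldings are equivalent if and only if their moduli differ by $\psi_j\mapsto\psi_j^{[\mu]}$ with $\mu\in\mathbb C\{\varepsilon\}$.

So the moduli space is the set of solutions of (W) modulo $\mathbb C\{\varepsilon\}$. Only boundedness is assumed near the discriminant and near $\varepsilon=0$.

### 1.5 Method

The factor $q$ is Écalle's twist [E2], in the form used for single germs by Teyssier [T1, T2]. Gluing in the parameter by uniqueness of normal forms is the strategy of [HR, RT2]. For $k=1$, (W) is the comparison with the Glutsyuk modulus used in [CR].

The new analytic point is to work on a domain whose corners are the zeros of $q$. There the homological equation gains a full derivative in $y$, uniformly in $\varepsilon$, and its cokernel is read at the corners. This replaces the triangular structure that an analytic center manifold provides in [RT2].

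## 2. Preliminaries

Let $\Phi^s$ be the flow of $P(1+ax^k)^{-1}\partial_x$, and put $\theta=\log y$. We use the following known results.

**Preparation** [RT1, §3], [R1]. A generic saddle-node unfolding is conjugate to a unit times $P\partial_x+(PR_0(x)+(1+ax^k)y+y^2R_2(x,y))\partial_y$. A generic parabolic unfolding is conjugate, after a dilation, to a family $f\equiv\Phi^{2\pi i}\pmod{P^2}$. The parameters are canonical, as stated in §1.2.

**Fibered equivalences** [RT1, §§8–10]. Orbitally equivalent prepared saddle-node unfoldings are equivalent by a map preserving $x$. They are conjugate exactly when some such map matches their time forms, up to the differential of a holomorphic function along the leaves.

**Polynomial vector fields** [DES, BD]. Suppose $P$ has simple roots. Each separatrix is homoclinic or lands at a sink or source, and each sink or source receives one. Landing persists under perturbation. In the coordinate $z=\int dx/P$, the complementary regions are strips joining a source to a sink, or half-cylinders around centers, bounded by homoclinic loops. For stable $\varepsilon$, each zone contains one even and one odd sector, and the zones are the edges of a tree on the roots.

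To obtain (2), first linearize $((1+ax^k)y+y^2R_2)\partial_y$ with $(x,\varepsilon)$ as parameters. This gives (1). If the time form is then $\sum u_n(x)y^n\,dx/P$, subtract the differential of $\sum_{n\ge1}u_ny^n/(n(1+ax^k))$. The result has the form $(Q/P+h)dx$.

An *equivalence* of equations (1) is a holomorphic change $\tilde y=Y(x,y,\varepsilon)$ carrying one to the other. It is defined for small $(x,\varepsilon)$ and $y$ near a circle, or near $0$ in the saddle-node case. On $P=0$ it satisfies $yY_y=Y$. Hence $Y=ye^N$, with $N$ independent of $y$ modulo $P$.

**Lemma 1.** Every $f\equiv\Phi^{2\pi i}\pmod{P^2}$ is the holonomy of an equation (1) on an arbitrarily large annulus. Two such families are conjugate if and only if their equations, on a large enough annulus, are equivalent.

*Proof.* The identification $(\theta+2\pi i,x,\varepsilon)\sim(\theta,f(x),\varepsilon)$ defines a germ of manifold along $\mathbb C^*$, foliated by the curves $(x,\varepsilon)=\text{const}$. On it, $\Phi^\theta(x)$ is well defined modulo $P^2$. By [Si], $\mathbb C^*$ has a Stein neighborhood, so Cartan's Theorem B lifts this section to a function $X$. Composing with the inverse of $X|_{\theta=0}$, we may assume $X=x$ at $\theta=0$. In the coordinates $(X,y)$ the foliation has the form (1), and its holonomy is $f$.

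An equivalence conjugates holonomies. Conversely, a conjugacy extends along the leaves to a map preserving $y$ whose first component is $\equiv x\pmod P$. Since $(\Phi^s(x)-x)/P=s$ at $x=\varepsilon=0$, this component equals $\Phi^{N(x,y)}(x)$ with $N$ holomorphic. Moreover $N$ is constant on $x=\varepsilon=0$, because both equations transport $x$ by $\Phi^\theta$ modulo $P^2$. Slide the image point in its leaf above $\Phi^s(x)$, from $s=N$ to $s=0$. Along the way $d\theta/ds=1+O(P)$, and we obtain an equivalence. ∎

**The exceptional set.** The residues of $dx/P$, whose sum is zero, are local coordinates off the discriminant. Indeed, a variation $\dot P$ fixing them satisfies $\dot P=S'P-SP'$ with $\deg S\le k$. Since $\deg\dot P<k$, this forces $S=0$.

Let $\mathcal E$ be the union of the discriminant and the set where two partitions have real periods. It is closed and has zero $(2k-1)$-dimensional measure. Outside $\mathcal E$, every parameter is stable or a wall point, and the wall points form smooth real hypersurfaces. A wall point has only one loop, since two loops would separate the roots differently.

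## 3. The linear problem

### 3.1 The domain

Replace $x$ by $rx$ and $\varepsilon_m$ by $r^{k+1-m}\varepsilon_m$. Put
$$c=r^{-k},\qquad q=1-x^{2k},\qquad\tau=cqb/P,\qquad\eta=|\varepsilon|+(1+|a|)/c .$$
We always take $r$ small and then $\varepsilon$ small. Thus $\eta$ is small and $b=1+O(\eta)$. Constants $C$ depend only on $k$.

Let $T=-(x^k+x^{-k})/k$, so that $T'=q/x^{k+1}$. Define
$$K=\{0\}\cup\{0<|x|\le1:\ |\operatorname{Re}T|+|\operatorname{Im}T|\ge2/k\}.$$
This closed Jordan domain meets the unit circle at the *corners* $\omega_j=e^{i\pi j/k}$. Let $\beta_j$ be the arc of $\partial K$ between $\omega_j$ and $\omega_{j+1}$, oriented from its even end to its odd end. Fix a compact neighborhood $K'$ of $K$ on which $1+sx^{2k}\ne0$ for $0\le s\le1$.

The function $\tau-(c+ax^k)/P$ is a polynomial. Let $\rho$ be its primitive vanishing at $0$, and set $J(x)=\Phi^{\rho(x)}(x)$. At $\varepsilon=a/c=0$ we have $J=x(1+x^{2k})^{-1/k}$, so $J$ is defined near $K'$ for small $\eta$. It is invertible near $0$, fixes the roots, and pulls $dt$ back to $\tau\,dx$. Also
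$$\frac{J'}q=\frac{b}{1+aJ^k/c}\cdot\frac{P\circ J}P$$
is holomorphic and bounded. Hence $J$ transforms (1) into
$$d\theta/dx=\tau+qg,\tag{6}$$
with a new $g$ that is $O(r)$ on $K'$. A normal form is an equation (6) with $g=R$ and $|R|<\delta$ on $\{|x|\le1\}\times A_4$. Conversely, the germ of $J$ at $0$ carries any equation (6) to an equation (1).

We pull back $t$ and $z=\int_\infty^x dx/P$ by $J$. Then $dt=\tau\,dx=(c+aJ^k)\,dz$. Where $|T|\le20$ we have $z=T+O(\eta)$ and $dz=(1+O(\eta))\,dT$. The values $t_j=t(\omega_j)$ satisfy
$$\operatorname{Re}t_j=(-1)^{j+1}(2/k+o(1))\,c .$$

### 3.2 Estimates on paths

A path $\gamma$ in $K\setminus\{P=0\}$ is *admissible* if $z$ describes along it the graph of a 3-Lipschitz function over the whole real axis. We parametrize it by $s=\operatorname{Re}t/c$, so that $|dt|\le Cc\,ds$.

Near a corner, $|t-t_j|\asymp c|q|^2$. An $s$-interval of length 1 contains a bounded number of passages near corners. Hence
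$$|dx|+\Big|\frac{dP}P\Big|\le\frac{C\,ds}{|q|},\qquad\int_I\frac{ds}{|q|}\le C|I|^{1/2}\quad(|I|\le1).\tag{7}$$
Let $\|S\|_\gamma$ be the supremum of $|S|$ plus its $\frac12$-Hölder seminorm in $s$. This is an algebra norm. By (7), $\|S\|_\gamma\le C\sup_{K'}|S|$ for $S$ holomorphic on $K'$.

**Lemma 2.** Let $n$ be a nonzero integer. On an admissible path, $w_t+nw=S$ has a unique bounded solution, and
$$|n|\sup|w|\le C\sup|S|,\qquad |n|\,\|w\|_\gamma\le C\|S\|_\gamma,\qquad\sup|w_t|\le C(|n|c)^{-1/2}\|S\|_\gamma .$$

*Proof.* For $n>0$,
$$w(t)=\int_{-\infty}^te^{n(t'-t)}S(t')\,dt',\qquad w_t=\int_{-\infty}^tne^{n(t'-t)}\big(S(t)-S(t')\big)\,dt'.\tag{8}$$
For $n<0$, integrate from $+\infty$. This gives the first and third bounds. For the Hölder bound, integrate $w_t$ when $|s-s'|\le1/(|n|c)$, and use $nw=S-w_t$ otherwise. ∎

**Lemma 3.** Let $S$ be holomorphic on $K'$ and let $(-1)^jn<0$. Let $w^{j-1},w^j$ be the solutions on admissible paths containing $\beta_{j-1},\beta_j$. At the common endpoint $\omega_j$ of these arcs,
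$$w^j_t-w^{j-1}_t=(|n|c)^{-1/2}\Big(C_jS'(\omega_j)+O(\eta^{1/2})\sup_{K'}|S|\Big),$$
where $C_j\ne0$ depends only on $j$ and $k$.

*Proof.* Take $j$ odd; the even case is symmetric. Put $v=(t-t_j)/c$. Then
$$v=k(1+O(\eta))(x/\omega_j-1)^2+O((x-\omega_j)^3).$$
So on the parts of the two paths preceding $\omega_j$,
$$S(\omega_j)-S=(1+O(\eta))\,\omega_jS'(\omega_j)\sqrt{v/k}+O(|v|)\sup|S|.$$
The square root is continued from $\arg v\approx3\pi/4$ on one path and from $\arg v\approx-3\pi/4$ on the other. Insert this in (8), with $\lambda=nc$. The main terms are given by
$$\int_{-\infty}^0\lambda e^{\lambda v}\sqrt v\,dv=\pm i\,\Gamma(3/2)\lambda^{-1/2},$$
with opposite signs on the two paths. The remainder contributes $O(1/\lambda)\sup|S|$. ∎

We will use the following fact with Lemma 3. For $\deg R<k$, write $(x^{k+1}R)'=x^k\tilde R$. The map $R\mapsto\tilde R$ is a bijection of the polynomials of degree $<k$. Therefore, with $j$ running over the $k$ indices of either parity,
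$$R\mapsto\big((x^{k+1}R)'(\omega_j)\big)_j\ \text{ is an isomorphism onto }\mathbb C^k.\tag{9}$$

### 3.3 The homological equation on $K$

Let $\gamma_j$ consist of $\beta_j$ and the two radii to its endpoints, parametrized by $\operatorname{Re}T$. Let $\mathcal B$ be the Banach algebra of functions continuous on $K$ and holomorphic inside, with finite norm $\|S\|=\max_j\|S\|_{\gamma_j}$.

**Lemma 4.** For $n\neq0$ and $F\in\mathcal B$ there are $w\in\mathcal B$ and a polynomial $R$ of degree $<k$ with
$$w'+n\tau w=q(F-R),\qquad c|n|\,\|w\|+\|R\|\le C\|F\|.$$
They depend linearly on $F$ and holomorphically on $\varepsilon$. For $n=0$ the equation is solved by $R=0$ and $w=\int_0^xqF\,dx$, with $\|w\|\le C\|F\|$.

*Proof.* The case $n=0$ follows from (7). Let $n>0$; the case $n<0$ is symmetric. Put $D=c^{-1}d/dT$. We claim that
$$(w,R)\mapsto Dw+nw+x^{k+1}R$$
is an isomorphism onto $\mathcal B$, with inverse bounded by $C$, for the norm $n\|w\|+\|Dw\|+\|R\|$.

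Every point of the sector of $K$ bounded by $\gamma_j$, other than $0$, lies on a 1-Lipschitz graph in $T$ inside that sector. So (8), with $t=cT$, gives the unique bounded holomorphic solution of $Dw+nw=S-x^{k+1}R$ on each sector.

Neighboring solutions agree along the even radii. Along an odd radius they differ by a multiple of $e^{-nt}$, which vanishes exactly when $Dw$ has no jump at the corner. By Lemma 2, the jumps due to $S$ are $O((nc)^{-1/2}\|S\|)$. By Lemma 3 and (9), exactly one $R$ cancels them, and $\|R\|\le C\|S\|$. The solutions then glue, and the singularity at $0$ is removable. Lemma 2 gives the remaining bounds, proving the claim.

Now $w'/\tau=(P/b)\,x^{-k-1}Dw$. The function $Dw$ vanishes to order $k+1$ at $0$, so Cauchy's estimates give $\|x^{-k-1}Dw\|\le C\|Dw\|$. Hence $(w,R)\mapsto w'/\tau+nw+PR/b$ differs from the above isomorphism by $O(\eta)$, and is invertible. Let $(cw,R)$ be the preimage of $PF/b$. ∎

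## 4. Existence of normal forms

For a compact annulus $A$ and a Banach algebra of coefficients, we use the algebra norm
$$\Big\|\sum F_ny^n\Big\|_A=\sum\|F_n\|\max_A|y^n| .$$
Let $A^{\rm out}$ and $A^{\rm in}$ be $A$ enlarged and shrunk by a factor $e$ on each side. Our constants do not depend on $A$.

Applying Lemma 4 to each coefficient gives an operator $\mathcal L:F\mapsto(U,R)$ with
$$U_x+\tau U_\theta=q(F-R),\qquad\|U\|_A+\|U_\theta\|_A+\|R\|_A\le C\|F\|_A .$$
Here $R$ has degree $<k$ in $x$ and no $y^0$ term.

*Proof of Theorem A(1),(2).* We may assume $g$ is holomorphic on $A_7$, by Lemma 1 or by a dilation of $y$. Then $\|g\|_{A_6}=O(r)$. The map $\tilde y=y(1+U)$ carries $d\theta/dx=\tau+qR$ to (6) provided that
$$(U,R)=\mathcal L\big[(1+U)\,g(x,y(1+U))-R\,(U+U_\theta)\big].$$
The first term in the bracket is $\sum g_ny^n(1+U)^{n+1}$. It is holomorphic in $U$ and is $O(r)$ for $\|U\|_{A_5}\le1/2$. The second term is quadratic. So the right side is a contraction on a ball of radius $O(r)$ for the norm $\|U\|_{A_5}+\|U_\theta\|_{A_5}+\|R\|_{A_5}$.

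Its fixed point is holomorphic in $\varepsilon$ and gives a normal form. If $yg$ is a power series in $y$, the iteration preserves the same property for $yU$ and $yR$.

For a vector field, the time form has now become $q(B/P+h)dx$, with a new power series $h$ in $y$ of finite $A_5$-norm. Since $R$ is small, the linear equation $(N,E)=\mathcal L[h-RN_\theta]$ has a solution. It consists of power series in $y$, because $RN_\theta=(yR)N_y$. Along the leaves, $dN=q(h-E)dx$. This gives (4). ∎

## 5. Construction of the modulus

From now on the coefficients of $g$ carry the supremum norm on $K'$. The annulus $A$ has logarithmic width at least 2, and $\|g\|=\|g\|_A\le\delta_0$, with $\delta_0=\delta_0(k)$ small.

### 5.1 Charts

Put $G=qg/\tau=Pg/(cb)$. Above an admissible path, $H=\theta-t+w$ is a first integral of (6) exactly when
$$w_t+w_\theta=-G(1+w_\theta).\tag{10}$$
We call $H$ a *chart* if $\|w_\theta\|_A<\infty$, with the supremum norm on coefficients.

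The mode $w_0$ does not occur on the right of (10). By Lemma 2, Picard iteration converges on the other modes, in both the supremum and Hölder norms. So there is a chart, unique up to an additive constant, and
$$\|w_\theta\|_A\le C\|g\|/c,\qquad\sum_{n\ne0}|n|^{1/2}\sup|\partial_tw_n|\max_A|y^n|\le Cc^{-3/2}\|g\|.\tag{11}$$
Uniqueness also holds on any subannulus or circle. The zero mode satisfies $\partial_tw_0=-[G(1+w_\theta)]_0$.

Call an admissible path *proper* if its two ends are straight rays in $z$ converging to simple roots. It then has finite length and $G\to0$ at its ends, so $w$ tends to a constant at each end.

**Lemma 5.** Proper paths that are homotopic as arcs between punctures have the same charts. Precisely, lift them compatibly to the universal cover of $K\setminus\{P=0\}$. Their charts define one function $w$ on the union of all such lifts. It is holomorphic in the interior, satisfies Cauchy's theorem, and has the same end limits along all the lifts. It depends holomorphically on $g$ and locally on $\varepsilon$.

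*Proof.* First let $g$ have finitely many modes. The coefficients of the Picard iterates on one path solve linear differential equations, so they continue to the universal cover.

Near a root, the end rays of two homotopic paths lie in a common half-plane in $z$. By induction, the iterates are bounded on the convex hull of these rays. Indeed, take a forward end. For $n>0$, integrate along rays from a transversal segment. For $n<0$, the integral from infinity is independent of the ray, by Cauchy's theorem. Backward ends are symmetric.

By uniqueness in Lemma 2, the continued iterates are those of the second path. The zero mode is a primitive of a form that is $O(|dx|)$, so its end limits agree too. Uniform convergence, and then approximation of $g$, give the assertions about $w$.

To vary $\varepsilon$, keep a compact part of the path fixed and move the end rays by the flow of $P\partial_x$. The paths used below have slope at most 2, so they remain proper. Each iterate is then holomorphic in $(g,\varepsilon)$. ∎

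### 5.2 Transition maps

Let $\varepsilon$ be stable. We push the separatrices into $K$, keeping their names.

- Replace the part of $\sigma_j$ adjacent to infinity, up to $|\operatorname{Re}z|=10$, by a segment in $T$ ending at $\omega_j$.
- Any other visit to $|z|\le3$ lies on a horizontal segment $|\operatorname{Re}z|\le10$ crossing some sector $m$. Replace it by $\beta_m$, joined to the two endpoints by segments in $T$.

Let $\Gamma_j$ consist of $\sigma_j$, $\beta_j$ and $\sigma_{j+1}$. It is proper, has slope at most 2, and is homotopic to the trajectories of the zone containing sector $j$.

By Lemma 5, each zone has a chart. The zones form a tree. So there is a unique choice of constants for which $w$ has a single limit $\nu(x)$ at each root $x$, with $\sum\nu(x)=0$. This defines $H_j=\theta-t+w^j$ on $\Gamma_j$.

**Lemma 6.**

(a) Along $\sigma_j$ we have $H_j=H_{j-1}+\varphi_j(H_{j-1})$. The function $\varphi_j$ is periodic, holomorphic on the region swept out by $H_{j-1}$, and tends to $0$ as $(-1)^j\operatorname{Re}u\to+\infty$.

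(b) $|w_0^j|\le C\|g\|$ on $\beta_j$.

(c) If $g$ has saddle-node type, so does $\psi$.

*Proof.* (a) By (11), $H_{j-1}$ is injective in $\theta$. Both $H_j$ and $H_{j-1}$ are constant on solutions, so $w^j-w^{j-1}$ is a function of $H_{j-1}$. For fixed $\theta$ we have $\frac d{ds}\operatorname{Re}H_{j-1}\le-c/2$. So the images of $A$ sweep monotonically to infinity. At the root, $w^j-w^{j-1}\to0$.

(b) The function $\varphi_j$ has mean zero, so $[(w^j-w^{j-1})(1+w^{j-1}_\theta)]_0=0$. With (11), this gives $|w^j-w^{j-1}|\le C\|g\|$ at $\omega_j$. Also $w_0^j$ varies by at most $C\|g\|$ along $\beta_j$. So on $\partial K$ all the $w_0^j$ lie within $C\|g\|$ of a single constant $\nu_*$.

By Schwarz's lemma, along $\sigma_j$,
$$|w^j_0-w_0^{j-1}|\le C\|g\|e^{-c|s-s(\omega_j)|/2}.$$
For each zone, join its two paths by small arcs near their ends and apply Cauchy's theorem to $w_0\,dP/P$. Summed over the zones, the small arcs make one turn around each root. In the limit,
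$$0=2\pi i\sum\nu(x)=\int_{\partial K}w_0\frac{dP}P+\sum_j\pm\int_{\sigma_j}(w^j_0-w_0^{j-1})\frac{dP}P .$$
By (7), the right side is $2\pi i(k+1)\nu_*+O(\|g\|)$. Hence $|\nu_*|\le C\|g\|$.

(c) The function $Y=ye^w$ satisfies $Y_t+yY_y-Y+(yG)Y_y=0$. Since $yG$ is a power series, the negative Laurent coefficients of $Y$ satisfy a closed homogeneous system. By Lemma 2 and the smallness of $G$, they vanish.

So $Y$ extends to the disc. It is injective there, because it is injective on the boundary circle. For even $j$, $e^{\psi_j(u)}$ is therefore an entire function of $e^u$. It equals $e^u+O(1)$ at infinity, so it is a translation. ∎

By (b), $\varphi_j(\theta-t_j)$ is defined and bounded by $C\|g\|$ for $y\in A^{\rm in}$, and hence on the half-plane beyond. So the modulus is a datum.

By uniqueness of charts and Lemma 5, the modulus does not depend on $A$ or $r$. An equivalence $\tilde\theta=\theta+N$ pulls charts back to charts, and adds $N(x)$ to $\nu(x)$. So it changes the modulus by a translation, whose size $\mu(\varepsilon)$ is the mean of $N$ over the roots. This is a holomorphic germ, which proves the "only if" part of Theorem B(3).

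## 6. Necessity of wall-crossing

At a wall point, push the loop into $K$ as above. It becomes a path $\ell$ from $\omega_p$ to $\omega_l$. When the loop breaks, each of its two separatrices misses infinity and follows a neighboring one. Up to homotopy,
$$\begin{aligned}
\text{side }+&:\quad\sigma_p=\ell\,\beta_{l-1}\sigma_{l-1},&\sigma_l&=\sigma_{p-1}\beta_{p-1}\ell,\\
\text{side }-&:\quad\sigma_p=\ell\,\beta_{l}\,\sigma_{l+1},&\sigma_l&=\sigma_{p+1}\beta_{p}\,\ell .
\end{aligned}\tag{12}$$
The other separatrices persist.

If the same separatrix occurs on both sides of a formula, it spirals to a center bounded by the loop. We then represent it by a path that makes one turn and continues into the half-cylinder along a ray of slope $\pm1$.

This gives two systems of proper paths $\Gamma_j^\pm$, defined on a full neighborhood of the wall point. Section 5 applies to both. They yield maps $\psi^\pm$, holomorphic in $\varepsilon$, which agree with the modulus on the respective sides.

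**Proposition 7.** At small wall points these maps satisfy (W), on the strips $e^{u+t_j}\in (A^{\rm in})^{\rm in}$.

*Proof.* Put $\hat H_j^\pm=\kappa_j^\pm(H_j^\pm)$, so that $\hat H_j^\pm=\chi_j^\pm(\hat H_{j-1}^\pm)$. We show that each $\mu_j=\hat H_j^--\hat H_j^+$ is constant. This is clear for $j\notin\{p-1,p,l-1,l\}$, since then $\Gamma_j^+=\Gamma_j^-$.

By (12), sectors $p-1$ and $l-1$ share a zone on side $+$, and sectors $p$ and $l$ share a zone on side $-$. So $H^+_{p-1}=H^+_{l-1}-\Lambda$ and $H_p^-=H_l^--\Lambda$. Formulas (5) then say that, for both signs,
$$\hat H_{p-1}=\hat H_l-\Lambda,\qquad\hat H_p=\hat H_{l-1}-\Lambda\qquad\text{along }\ell.\tag{13}$$

We claim that $\mu_{p-1}=\mu_l$ is constant, and equals $\nu^-(x)-\nu^+(x)$ at each of the $n_1$ roots on that side of the loop.

*Case $l\not\equiv p-1$.* Here $\kappa_l^+=\kappa^-_{p-1}=\mathrm{id}$, and (12) gives
$$\Gamma_l^+=\sigma_{p-1}\beta_{p-1}\ell\,\beta_l\,\sigma_{l+1}=\Gamma^-_{p-1}.$$
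So the two charts differ by a constant, which equals $\nu^--\nu^+$ at the ends of this path. The other roots on this side are linked to those ends by paths common to both systems. The claim follows.

*Case $l\equiv p-1$.* The closed path $\beta_{p-1}\ell$ bounds a disc containing a single root $x_0$, a center. In $z$, the universal cover of the punctured disc is the region above a periodic 2-Lipschitz graph.

Rays of slope $-3$ foliate this region. Those meeting the graph before a given lift of $\omega_l$ extend to proper paths homotopic to $\Gamma^+_{p-1}$. By Lemma 5, $H^+_{p-1}$ is holomorphic on the region they cover. Its real part increases toward the root, so $\hat H^+_{p-1}$ is defined there.

By (13), $\hat H^+_{p-1}-\theta+t$ is invariant under one turn. (A first integral is determined by its values above one point.) It therefore descends to the punctured disc, and it tends to $\nu^+(x_0)$ at $x_0$. Rays of slope $+3$ give the same conclusion on side $-$, with limit $\nu^-(x_0)$.

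Both first integrals are charts, over a smaller annulus, on the admissible path that runs around $\beta_{p-1}\ell$ infinitely often. So they differ by a constant, which must be $\nu^-(x_0)-\nu^+(x_0)$. This proves the claim.

The other side of the loop is symmetric. Since $\sum\nu^\pm=0$, we get $n_1\mu_{p-1}+n_2\mu_p=0$. Finally, Lemma 6(b) gives $|\mu_j|\le1$. ∎

This proves Theorem B(1) for equations.

## 7. Realization at one parameter, and uniqueness

Let $\varepsilon$ be stable, or a wall point with a chosen side. Let $\mathcal R_A$ be the Banach space of functions $R$ of degree $<k$ in $x$, with no $y^0$ term and with $\|R\|_A<\infty$.

**Proposition 8.** There are $\delta_1,\delta_2>0$, depending only on $k$, with the following property. Let the $\varphi_j$ be periodic, holomorphic on half-planes, and tend to $0$ as $(-1)^j\operatorname{Re}u\to+\infty$. Suppose
$$|\varphi_j(\theta-t_j)|\le\delta_2c^{-3/2}\quad\text{for }y\in A^{\rm out}.$$
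Then exactly one $R\in\mathcal R_A$ with $\|R\|_A\le\delta_1$ has transition maps $\mathrm{id}+\varphi_j$. It depends holomorphically on $\varepsilon$ and $\varphi$, and has saddle-node type if the data do.

Conversely, the transition maps of any $R\in\mathcal R_A$ with $\|R\|_A\le\delta_0$ satisfy $|\varphi_j(\theta-t_j)|\le Cc^{-3/2}\|R\|_A$ on $A^{\rm in}$.

*Proof.* Let $\mathrm{id}+\hat\varphi_j$ be the transition maps of $R$. By (10), $(1+G)H_\theta=1-w_t$. Differentiating the transition relation in $\theta$ gives, at $\omega_j$,
$$\hat\varphi_j'(H_{j-1})=\frac{w_t^{j-1}-w_t^j}{1-w_t^{j-1}}.\tag{14}$$

Let $W$ be the algebra of series in $y$ with norm $\sum(1+|n|)^{1/2}|F_n|\max_A|y^n|$. Since $G_0=0$, we have $\partial_tw_0=O(\|R\|^2/c^2)$. With (11), the right side of (14) has $W$-norm at most $Cc^{-3/2}\|R\|$. As $\hat\varphi_j$ has mean zero, the converse statement follows.

Let $\Pi_j$ be the projection onto the modes with $(-1)^jn<0$. Define maps from the $\delta_0$-ball of $\mathcal R_A$ to $\bigoplus_j\Pi_jW$ by
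$$\mathcal F_j(R)=c^{3/2}\,\Pi_j\big[\hat\varphi_j'(H_{j-1})\big],\qquad\mathcal G_j(R)=c^{3/2}\,\Pi_j\big[\varphi_j'(H_{j-1})\big],$$
both evaluated at $\omega_j$.

The map $\mathcal F$ is holomorphic, with $\|\mathcal F(R)\|\le C\|R\|$. Its differential at $0$ acts mode by mode, through the jumps of Lemma 3 for the source $-PR_n/(cb)$. By (9) it is invertible, with inverse bounded by $C$.

By (11) and Lemma 6(b), $\|w^{j-1}\|_W\le C\|R\|\le1/2$ at $\omega_j$. Write $\varphi_j(\theta-t_j)=\sum\alpha_ny^n$. Then $\varphi_j'(H_{j-1})=\sum n\alpha_ny^ne^{nw^{j-1}}$. So $\mathcal G$ is holomorphic and bounded by $C\delta_2$.

By Cauchy's estimates, $R\mapsto R-D\mathcal F(0)^{-1}(\mathcal F-\mathcal G)(R)$ is a contraction of the $\delta_1$-ball when $\delta_2\ll\delta_1\ll\delta_0$. Hence $\mathcal F=\mathcal G$ has exactly one solution there, and it depends holomorphically on the parameters.

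For this solution put $F=(\hat\varphi_j-\varphi_j)'$, with $j$ odd. Fix a circle in the interior of $A$. The function $F$ is holomorphic in $e^u$ inside the image of this circle under $e^{H_{j-1}}$. Since $\Pi_j[F(H_{j-1})]=0$, the function $F(H_{j-1})$ is holomorphic in $y$ outside the circle, including at $\infty$. Gluing the two discs by $e^{H_{j-1}}$ gives a holomorphic function on a sphere. So $F$ is constant, and hence zero. Even $j$ is symmetric. Thus $\hat\varphi_j=\varphi_j$.

For data of saddle-node type, run the same contraction with both the unknowns and the equations restricted to the modes $n\ge-1$. For odd $j$ nothing changes. For even $j$, Lemma 6(c) gives $e^{\hat\psi_j}=e^u+\hat\alpha$, while $e^{\psi_j}=e^u+\alpha$. With $H=H_{j-1}$,
$$F(H)=\frac{(\alpha-\hat\alpha)e^H}{(e^H+\alpha)(e^H+\hat\alpha)}=(\alpha-\hat\alpha)\,e^{t_j}y^{-1}(1+O(\delta_0)).$$
Its $y^{-1}$ coefficient vanishes, so $\alpha=\hat\alpha$. ∎

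*Proof of Theorems A(3) and B(3) for equations.* Suppose the moduli of two normal forms $R,\tilde R$ satisfy $\psi=\tilde\psi^{[\mu]}$. Fix a small stable $\varepsilon$. Then $R^*(x,y)=\tilde R(x,e^\mu y)$ has the same transition maps as $R$.

By the converse part of Proposition 8, $|\varphi_j(\theta-t_j)|\le C\delta c^{-3/2}$ on both $A_2$ and $e^{-\mu}A_2$. By the maximum principle, this holds on the smallest annulus containing both.

Choose $\delta$ with $C\delta\le\min(\delta_1,\delta_2)$. Proposition 8 gives a solution on the smallest annulus containing $A_1\cup e^{-\mu}A_1$. By uniqueness, it restricts to $R$ on $A_1$ and to $R^*$ on $e^{-\mu}A_1$. So $R=R^*$ as Laurent series, and by continuity this holds for all small $\varepsilon$.

Together with §§4–5, this proves both statements. ∎

## 8. Sufficiency of wall-crossing

*Proof of Theorem B(2) for equations.* Let $\psi$ be a datum satisfying (W), and take $A=A_{10}$. By Schwarz's lemma, $\varphi_j(\theta-t_j)=O(e^{-c/k})$ on $A^{\rm out}$.

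So for small $r$, Proposition 8 applies at every small stable $\varepsilon$. It gives a holomorphic function $R(\varepsilon)$ with $\|R(\varepsilon)\|_A\le\delta_1$. At a wall point this function has one-sided limits $R^\pm$, and the transition maps of $R^\pm$ on side $\pm$ are $\psi^\pm$.

We claim that $R^+=R^-$. Let $\hat\psi$ be the transition maps of $R^-$ on side $+$, and let $\hat\kappa$ be the associated maps (5). By Proposition 8, it suffices to prove $\hat\psi=\psi^+$.

The pair $(\psi^+,\psi^-)$ satisfies (W) by hypothesis, and $(\hat\psi,\psi^-)$ satisfies it by Proposition 7. Eliminating $\chi^-$ gives new constants $|\mu_j|\le2$, with $n_1\mu_{p-1}+n_2\mu_p=0$, such that on the line $\operatorname{Re}(u+t_j)=0$,
$$\hat\psi_j=L_j\circ\psi_j^+\circ L_{j-1}^{-1},\qquad L_j=\hat\kappa_j^{-1}\circ(\kappa_j^++\mu_j).\tag{15}$$

Let $d$ be the maximum of $|\hat\psi_j-\psi^+_j|$ on these lines, and let $m=\max|\mu_j|$. Below, $o(1)$ denotes a quantity that is arbitrarily small when $r$, and then $\varepsilon$, are small.

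Formulas (5) evaluate the transition maps at depth $\operatorname{Re}\Lambda-O(c)$ in their half-planes. So Schwarz's lemma gives, on fixed vertical strips,
$$\hat\kappa_j-\kappa_j^+=o(1)\,d,\qquad\hat\kappa_j'=1+o(1).$$
In the Koenigs case one sums a geometric series. Hence $L_j(u)=u+\mu_j+o(1)(d+m)$. Since $(\psi_j^+)'=1+o(1)$ near the lines, (15) yields
$$\hat\psi_j-\psi^+_j=\mu_j-\mu_{j-1}+o(1)(d+m).$$

The left side has mean zero over a period. Therefore $\mu_j-\mu_{j-1}=o(1)(d+m)$, and then $d=o(1)(d+m)$. The relation $n_1\mu_{p-1}+n_2\mu_p=0$ gives $m\le2k\max|\mu_j-\mu_{j-1}|$. So $d=m=0$, which proves the claim.

Thus $R(\varepsilon)$ extends continuously across the walls. By Morera's theorem it is holomorphic outside $\mathcal E$. A closed subset of a domain in $\mathbb C^k$ with zero $(2k-1)$-dimensional measure is removable for bounded holomorphic functions [Sh]. Hence $R$ is holomorphic on a neighborhood of $\varepsilon=0$.

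The equation $d\theta/dx=\tau+qR$, carried to the form (1) by $J$, has modulus $\psi$. It has saddle-node type if $\psi$ does. ∎

## 9. Vector fields

It remains to prove Theorems A(3) and B for conjugacy. Write the time form as $q(B/P+h)dx$.

**The modulus.** Along $\Gamma_j$, let $N^j$ be a bounded solution of
$$N_t+(1+G)N_\theta=qh/\tau .\tag{16}$$
This is the linear equation (10) with a different source. So existence, uniqueness up to a constant, (11) and Lemma 5 hold, with $\|h\|$ in place of $\|g\|$ in the bounds. No smallness of $h$ is needed.

Choose the constants so that $N$ has a single limit at each root. As in Lemma 6,
$$N^j-N^{j-1}=\zeta_j(H_{j-1}),$$
where $\zeta_j$ is bounded by $C\|h\|$ and tends to $0$ at infinity. The iteration preserves power series in $y$. So for even $j$, $\zeta_j$ is an entire function of $e^u$ vanishing at infinity, and hence zero.

The modulus of the vector field consists of the transition maps of the pairs $(H_j,N^j)$. Adding an exact form to the time form does not change it. The proof of Proposition 7 used only uniqueness, homotopy invariance and the limits at the roots, so it applies to these pairs. This proves B(1) and the "only if" part of B(3).

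**Realization at one parameter.** Let $g=R$ be small and let $h=E$ be as in (4). At $\omega_j$, the analogue of (14) is
$$\zeta_j'(H_{j-1})=\frac{N_t^{j-1}-N_t^j}{1-w_t^{j-1}}.$$
The linear map $E\mapsto\big(c^{3/2}\Pi_j[\zeta_j'(H_{j-1})]\big)_{j\text{ odd}}$ is bounded by $C$ and holomorphic in $R$. At $R=0$ it is the restriction of $-D\mathcal F(0)$ to the positive modes. It is therefore uniformly invertible for $\|R\|\le\delta_1$, if $\delta_1$ was chosen small enough.

The gluing argument of Proposition 8 now shows that any $\zeta$ defined on $A^{\rm out}$ comes from exactly one $E$. This $E$ is bounded in terms of $\zeta$ and depends holomorphically on the parameters.

**Uniqueness.** Suppose the moduli of two fields (4) differ by a translation $\mu$. Exchanging the fields if necessary, assume $\operatorname{Re}\mu(0)\le0$. By §7, $\tilde R(x,e^\mu y)=R(x,y)$. The function $\tilde E(x,e^\mu y)-E(x,y)$ is holomorphic near $A_3$ and has $\zeta=0$, so it vanishes. This proves A(3) and completes B(3).

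**Gluing.** Given a datum satisfying (W), construct $R$ as in §8. Then construct $E(\varepsilon)$ from $\zeta$ for stable $\varepsilon$.

At a wall point, (15) holds for the pairs. By §8, the first components of the two data agree and the first components of the $\mu_j$ vanish. The second components give
$$\hat\zeta_j-\zeta_j^+=\text{const}+o(1)\max_m\sup|\hat\zeta_m-\zeta_m^+|$$
on the same lines. Taking means shows that $\hat\zeta=\zeta^+$.

So $E$ is continuous across the walls, and it extends holomorphically as $R$ did. With $B\equiv Q/q\pmod P$, the field (4) realizes the datum. This completes the proofs of Theorems A and B. ∎
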